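\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcounter{letter}
\newenvironment{alist}{\begin{list}{(\alph{letter})}{\usecounter{letter}}}{\end{list}}
\newenvironment{pf}{\begin{trivlist} \item[Proof:]}{\qed \end{trivlist}}

\newcommand{\bracket}[1]{\langle #1 \rangle}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\Cat}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Hodge}{\mathcal{L}}
\newcommand{\q}{\mathbf{q}}
\newcommand{\lsl}{\mathfrak{sl}}
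\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Lyap}{\operatorname{Lyap}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spr}{\operatorname{spr}}
\newcommand{\rev}{\mathrm{rev}}

\begin{document}

\title[Fractional Level and Volume]{Quantum Groups at Fractional Level and Hyperbolic Volume}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a lower bound of volume conjecture type for the
Reshetikhin--Turaev invariants of quantum $\lsl_N$, in every rank. At
the fractional shifted level $\kappa=p/v$, subject to a coprimality
condition on $p$, the $\mathrm{PSU}(N)$ invariants of the cyclic covers
of a suitably random closed fibered hyperbolic three-manifold grow
exponentially in the volume, at a rate of at least $\kappa I/2\pi-O(1)$.
Here $I$ is the Dynkin index of the largest nilpotent orbit whose Jordan
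blocks have size at most the denominator $v$. For $N=v=2$ this is the
rate predicted by Chen and Yang. The bound comes from an inequality
valid for every strongly rational vertex operator algebra: central
charge $c<0$ forces a rate of at least $-c/12\pi$.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

Witten's Chern--Simons theory \cite{Witten} has an integer level, and
the invariants which Reshetikhin and Turaev \cite{RT} built to match it
use a quantum group at one particular root of unity for each level. The
algebra is much less selective. Sawin \cite{Sawin} constructed the
semisimple quotient of the tilting modules with no divisibility
assumption on the order of the root of unity, and determined when it is
modular. Many of the resulting theories correspond formally to
fractional levels, and his paper ends by asking what Chern--Simons
theory has to say about such levels.

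For $\lsl_2$ an answer was proposed by Chen and Yang \cite{CY}. They
conjectured that at the shifted level $p/2$, with $p$ odd, the invariant
of a closed hyperbolic three-manifold $M$ grows like
$\exp(p\Vol(M)/4\pi)$. The conjecture has been proven for fillings of
the figure-eight knot \cite{Ohtsuki,WY} and for families of fillings of
fundamental shadow links \cite{Shen,MWYY}, and its cusped version is
known for the fundamental shadow links themselves \cite{BDKY}. An upper
bound with a larger constant holds in general \cite{DK}. All of these
results rest on explicit formulas for $\lsl_2$. In higher rank the
tensor products have multiplicities and comparable formulas are missing.
As far as we know, no lower bound by the volume has been proven there
for closed manifolds.

This article gives such a bound for every $N$. Write the quantum
parameter as $\q=e^{\pi i/\kappa}$, so that $\kappa$ is the level plus
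$N$. Let $\kappa=p/v$ in lowest terms, and let $Z_\kappa$ be the
$\mathrm{PSU}(N)$ invariant, which uses the weights in the root lattice.
Write $N=mv+s$ with $0\le s<v$, and put
\begin{equation}\label{index}
I(N,v)=m\,\frac{v^3-v}{6}+\frac{s^3-s}{6}.
\end{equation}
In each genus $g\ge4$ we construct one random walk $\phi_n$ on the
mapping class group, which serves for all $N$ and $\kappa$, and whose
steps generate the group. Theorem~\ref{main} says that, with probability
tending to one, the mapping torus $M$ of $\phi_n$ is hyperbolic and its
cyclic covers $M_j$ satisfy
\begin{equation}\label{headline}
\limsup_{j\to\infty}\frac{\log|Z_\kappa(M_j)|}{\Vol(M_j)}\ \ge\
\frac{\kappa}{2\pi}\,I(N,v)-C,
\end{equation}
where $C$ does not depend on $p$. With probability bounded away from
zero, $\log|Z_\kappa(M)|/\Vol(M)$ itself satisfies the same bound. The
numerator $p$ must obey a coprimality condition
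(Definition~\ref{allowed}), which for each $N$ and $v$ holds on a
nonempty union of arithmetic progressions.

The number $I(N,v)$ is the Dynkin index of the homomorphism
$\mathrm{SL}_2\to\mathrm{SL}_N$ with Jordan type $(v,\ldots,v,s)$.
Composing it with the holonomy of $M$ gives a flat
$\mathrm{SL}_N(\CC)$ connection of volume $I(N,v)\Vol(M)$. Thus
(\ref{headline}) is the size of the contribution which this connection
would make to a Chern--Simons integral with coupling $\kappa$. The
denominator of the level selects the connection, a phenomenon of which
$\lsl_2$ shows only the two extreme cases. At integer level the
connection is trivial, as it must be for a unitary theory. For $v\ge N$
it comes from the principal $\mathrm{SL}_2$. In general it comes from the
nilpotent orbit whose closure is, by Arakawa \cite{Ar1}, the associated
variety of the simple affine vertex algebra at the same level.

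The proof computes no $6j$-symbols. It rests on Theorem~\ref{general},
which says that the three-manifold invariant of any strongly rational
vertex operator algebra of central charge $c<0$ grows, in the same sense,
at a rate of at least $-c/12\pi$. Over a complete curve in moduli space,
the vacuum is a holomorphic section of a projectively flat bundle of
negative degree, and this forces the monodromy to grow. That degree is a
multiple of the Weil--Petersson area of the curve. So is the average
growth of hyperbolic volume, and the area cancels in the ratio.

We do not prove a volume conjecture. Our bounds are lower bounds, they
concern random manifolds rather than a given one, and in
(\ref{headline}) the level is fixed before the manifold is chosen.
Corollary~\ref{norms} takes the limits in the usual order, but for
operator norms and on average. On the other hand the bounds hold at each
finite level, the manifolds are closed, and no link is inserted in them.

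Section 1 fixes notation and uses the theorem of Kazhdan and Wenzl
\cite{KW} to recognize the $\mathrm{PSU}(N)$ categories from their fusion
rules and a single twist.

Section 2 constructs a vertex operator algebra of central charge
$-6\kappa I(N,v)+O(1)$ whose module category is the $\mathrm{PSU}(N)$
category at $\kappa$, up to a pointed factor and a factor of bounded
rank. When $v<N$ there is no rational principal W-algebra of $\lsl_N$ at
this level. We use instead a chain of W-algebras of the level-rank dual
$\lsl_{p-N}$, one for each Jordan block of size $v$. The gluing theorem
is due to Creutzig, Kanade and McRae \cite{CKM2}, and chains of glued
W-algebras occur in the physics literature \cite{FG}. The realization of
categories of type $\lsl_N$ by vertex operator algebras is also the
subject of \cite{CGY}. What matters here is the size of the central
charge.

Section 3 restricts the bundle of coinvariants to a complete curve and
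produces a subharmonic function from the vacuum. It relies on the work of
Damiolini, Gibney and Tarasca \cite{DGT1,DGT2,DGT3}, and on the
comparison with the Reshetikhin--Turaev theory by Damiolini and Woike
\cite{DW}. Nonunitary quantum representations have been studied by other
complex geometric means in \cite{DE,Godfard}.

Section 4 constructs the random walk and bounds its Lyapunov exponents.
The walk is a simple case of the discretization of Furstenberg and of
Lyons and Sullivan \cite{LS}. The principle that the degree of a
holomorphic subbundle bounds a Lyapunov exponent from below is that of
Eskin, Kontsevich, M\"oller and Zorich \cite{EKMZ}.

Section 5 bounds the volume of the mapping tori along the walk by means of
renormalized volume. This tool was applied to mapping tori in
\cite{KM,BB}, and a law of large numbers for the volume of random
three-manifolds is due to Viaggi \cite{Viaggi}. For our walk the bound
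has an explicit constant.

Section 6 compares the two estimates and proves the theorems.

The following table lists $I(N,v)$ in small rank.

\vspace{6pt}
\begin{center}
\begin{tabular}{|r||c|c|c|c|c|c|c|}
\hline
$N$ & $2$ & $3$ & $4$ & $5$ & $6$ & $7$ & $8$\\
\hline\hline
$v=1$ & $0$ & $0$ & $0$ & $0$ & $0$ & $0$ & $0$\\
\hline
$v=2$ & $1$ & $1$ & $2$ & $2$ & $3$ & $3$ & $4$\\
\hline
$v=3$ & $1$ & $4$ & $4$ & $5$ & $8$ & $8$ & $9$\\
\hline
$v=4$ & $1$ & $4$ & $10$ & $10$ & $11$ & $14$ & $20$\\
\hline
$v\ge N$ & $1$ & $4$ & $10$ & $20$ & $35$ & $56$ & $84$\\
\hline
\end{tabular}
\end{center}
\vspace{6pt}

\section{Fractional Levels}

Let $N,k\ge2$ be coprime and put $p=N+k$. We write elements of the root
lattice of $\lsl_N$ as vectors in $\ZZ^N$ with sum zero, with the
standard inner product. Let $\rho$ be half the sum of the positive roots
and let $C(\lambda)=\bracket{\lambda,\lambda+2\rho}$. The highest root
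$\theta=(1,0,\ldots,0,-1)$ has $C(\theta)=2N$.

Suppose $\zeta=\q^2$ is a primitive $p$th root of unity. The simple
objects of the semisimple quotient of the tilting modules \cite{Sawin}
are labeled by the dominant weights with $\bracket{\lambda,\theta}\le k$.
Let $\PP(N,k;\zeta)$ be the full subcategory on the weights in the root
lattice. It is a ribbon category depending only on $\zeta$, with twist
$\zeta^{C(\lambda)/2}$ on $\lambda$. Its Grothendieck ring $K(N,k)$, with
the basis of simple objects, does not depend on $\zeta$. Reversing the
braiding replaces $\zeta$ by $\zeta^{-1}$, and so does complex
conjugation. The theory at shifted level $\kappa=p/v$ is that of
$\PP(N,k;e^{2\pi iv/p})$. We use three known facts.

\begin{alist}
\item The Grothendieck ring of the whole alcove is
$K(N,k)\otimes\ZZ[\ZZ/N]$. The category $\PP(N,k;\zeta)$ is modular, its
only invertible object is the unit, and it has no proper nontrivial
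fusion subcategory \cite{MW,Sawin2}.
\item A fusion category with the Grothendieck ring of the whole alcove is
equivalent, preserving labels, to the quantum group category for some
$\zeta$ with its associator twisted by a $3$-cocycle on the grading group
$\ZZ/N$ \cite{KW}.
\item A dominant weight $\lambda$ in the root lattice is a pair of
partitions $(\alpha,\beta)$ of the same size $b(\lambda)$, formed by its
positive and its negative entries. Transposing both partitions gives an
isomorphism of based rings $K(N,k)\cong K(k,N)$, which we write
$\lambda\mapsto\lambda^t$. This is level-rank duality \cite{OS}.
\end{alist}

In the notation of (c), $C(\lambda)$ is $2Nb(\lambda)$ plus twice the sum
of the contents of the boxes of $\alpha$ and $\beta$. Transposition
negates contents, so
\begin{equation}\label{casimir}
C(\lambda)+C(\lambda^t)=2p\,b(\lambda).
\end{equation}

\begin{lemma}\label{recognize}
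Let $\D$ be a ribbon fusion category with Grothendieck ring $K(N,k)$. Its
twist on $\theta$ is $\zeta^N$ for a unique primitive $p$th root of unity
$\zeta$, and there is a ribbon equivalence $\D\cong\PP(N,k;\zeta)$
preserving labels. In particular $\D$ is modular.
\end{lemma}

\begin{pf}
Apply (b) to $\D\boxtimes\operatorname{Vec}_{\ZZ/N}$. The cocycle does not
affect the part of degree zero, so as a fusion category $\D$ is some
$\PP=\PP(N,k;\zeta)$.

A braiding on $\PP$ is a tensor functor into the Drinfel'd center
$\PP\boxtimes\PP^{\rev}$ which splits the forgetful functor. Suppose its
image contains a simple object $X\boxtimes Y$ with $X$ not the unit.
Tensoring with the dual shows that the image contains
$(X\otimes X^*)\boxtimes1$, and hence by (a) all of $\PP\boxtimes1$. The
same holds for the second factor. Counting simple objects, the image is
one of the two factors, so the braiding is that of
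$\PP(N,k;\zeta^{\pm1})$. Two ribbon structures differ by a character of
the universal grading group, which is trivial by (a). Finally $\zeta^N$
determines $\zeta$, because $N$ is prime to $p$.
\end{pf}

Since $\theta^t=\theta$ and $\zeta^N=\zeta^{-k}$, we obtain the following.

\begin{corollary}\label{levelrank}
There is a ribbon equivalence $\PP(N,k;\zeta)\cong\PP(k,N;\zeta^{-1})$
taking $\lambda$ to $\lambda^t$.
\end{corollary}

Fix a closed oriented surface $\Sigma$ of genus $g\ge4$, with mapping
class group $\Mod$ and Teichm\"uller space $\T$. A modular category
$\Cat$ gives a three-manifold invariant $Z_\Cat$, normalized to be $1$ on
$S^2\times S^1$, and a projective representation $\Phi_\Cat$ of $\Mod$
\cite{Turaev}. We always scale $\Phi_\Cat(\phi)$ to have determinant one.
Its operator norm, its spectral radius $\spr\Phi_\Cat(\phi)$ and the
modulus of its trace are then well defined. The twists and the framing
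anomaly are roots of unity, so this scaling differs from that of the TQFT
only by a phase. Hence the mapping torus $M_\phi$ satisfies
$|Z_\Cat(M_\phi)|=|\tr\Phi_\Cat(\phi)|$, and
\begin{equation}\label{covers}
\limsup_{j\to\infty}\frac1j\log|Z_\Cat(M_{\phi^j})|=\log\spr\Phi_\Cat(\phi).
\end{equation}
The representation of a product $\Cat\boxtimes\Cat'$ is
$\Phi_\Cat\otimes\Phi_{\Cat'}$. That of a pointed category is a Weil
representation and has finite projective image. We will also use
M\"uger's theorem that a modular subcategory of a modular category is a
direct factor, with its centralizer as complement \cite{Mueger}.

\section{A Chain of W-Algebras}

A vertex operator algebra is \emph{strongly rational} if it is simple,
self-contragredient, of CFT type, $C_2$-cofinite and rational. Its modules
then form a modular category $\Rep V$, with twist $e^{2\pi iL_0}$
\cite{Huang}.

For coprime $p,p'\ge n\ge2$, let $W_n(p,p')$ be the simple principal
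W-algebra of $\lsl_n$ at shifted level $p/p'$. We recall its properties
from \cite{FKW,Ar1,Ar2,AvE,Creutzig}. It is strongly rational, has no
vectors of weight one, and has central charge
\begin{equation}\label{charge}
(n-1)\left(1-n(n+1)\frac{(p-p')^2}{pp'}\right).
\end{equation}
Its simple modules are the $L(\lambda,\mu)$, for dominant weights
$\lambda$ and $\mu$ of levels at most $p-n$ and $p'-n$, taken modulo the
simultaneous action of $\ZZ/n$ on the two alcoves. The lowest conformal
weight of $L(\lambda,\mu)$ is
\begin{equation}\label{weight}
\frac{p'}{2p}\,C(\lambda)+\frac{p}{2p'}\,C(\mu)
-\bracket{\lambda,\mu}-\bracket{\lambda+\mu,\rho}.
\end{equation}
The module $L(\lambda,\mu)$ is the fusion product of $L(\lambda,0)$ and
$L(0,\mu)$. Each of these two families obeys the fusion rules of its
alcove, and $L(\lambda,0)$ centralizes $L(0,\mu)$ when $\lambda$ is in the
root lattice.

Suppose $p-n\ge2$ and $p$ is prime to $n$. Then each simple module has
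exactly one label with $\lambda$ in the root lattice. By (\ref{weight})
the twist of $L(\theta,0)$ is $e^{2\pi inp'/p}$. So Lemma~\ref{recognize}
gives
\begin{equation}\label{split}
\Rep W_n(p,p')\cong\PP(n,p-n;e^{2\pi ip'/p})\boxtimes\E,
\end{equation}
where the simple objects of $\E$ are the $L(0,\mu)$. If $p'-n\le1$ then
$\E$ is pointed. If $p'-n\ge2$ and $p'$ is prime to $n$, then in the same
way $\E$ is the product of $\PP(n,p'-n;e^{2\pi ip/p'})$ and a pointed
category.

\begin{definition}\label{allowed}
Let $N,v\ge2$. An integer $k\ge2$ is \emph{allowed} if $p=N+k$ is prime
to $v$, and $k$ is prime to each positive term of the sequence
$N,\,N-v,\,N-2v,\ldots$.
\end{definition}

Each relevant prime excludes just one residue class of $k$, since for a
prime dividing both $v$ and some $N-jv$ the two conditions coincide. So
the allowed $k$ form a nonempty union of arithmetic progressions.

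\begin{proposition}\label{chain}
Fix $N,v\ge2$. For each allowed $k$ there is a strongly rational vertex
operator algebra $U=U(N,v,k)$ with
$$\Rep U\cong\PP(N,k;e^{2\pi iv/p})\boxtimes\A\boxtimes\E,$$
where $\A$ is pointed and $\E$ has at most $2^v$ simple objects. As
$k\to\infty$ its central charge is
$$c=-6\,\frac pv\,I(N,v)+O(1).$$
\end{proposition}

\begin{pf}
Write $N=mv+s$ with $0\le s<v$. For $0\le j\le m$ put
$$N_j=N-jv,\qquad p_j=k+N_j,\qquad \zeta_j=e^{2\pi iv/p_j}.$$
Each $p_j$ is prime to $v$, and hence to $p_j-v$. Let
$$W^{(j)}=W_k(p_j,p_{j+1})\quad(0\le j<m),\qquad W^{(m)}=W_s(p_m,v),$$
where the last algebra is omitted if $s\le1$, and let $W$ be their tensor
product. By (\ref{charge}) each of the first $m$ factors has central
charge $-k(v^2-1)+O(1)$, and the last has $-k(s^3-s)/v+O(1)$. The sum is
the stated value. We will obtain $U$ as a conformal extension of $W$.

Whenever $N_j\ge2$, let $\D_j\subset\Rep W^{(j)}$ be the first factor in
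(\ref{split}). For $j<m$ it is $\PP(k,N_j;\zeta_j^{-1})$, because
$p_{j+1}=p_j-v$. For $j=m$ it is $\PP(s,k;\zeta_m)$. By
Corollary~\ref{levelrank}, in both cases
$$\D_j\cong\PP(k,N_j;\zeta_j^{-1})\cong\PP(N_j,k;\zeta_j).$$
If moreover $j\ge1$, then $\Rep W^{(j-1)}$ has the factor
$\PP(k,N_j;\zeta_j)$, because $p_{j-1}=p_j+v$. This factor is
$\D_j^{\rev}$. Therefore
$$\Rep W\cong\D_0\boxtimes\A\boxtimes\E\boxtimes
\mathop{\boxtimes}_{j\ge1,\ N_j\ge2}\bigl(\D_j^{\rev}\boxtimes\D_j\bigr),$$
with $\A$ pointed. Here $\E$ is trivial if $s\le1$. Otherwise it is the
second factor of $\Rep W^{(m)}$, which has $\binom{v-1}{s-1}$ simple
objects.

Each $\D_j^{\rev}\boxtimes\D_j$ contains the canonical algebra
$\bigoplus_XX^*\boxtimes X$. This is a simple commutative separable
algebra with trivial twist, and its only simple local module is itself.
By \cite{HKL,CKM1,CKM2}, the product of these algebras is a simple
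conformal extension $U$ of $W$, whose ribbon category of modules is the
category of local modules. That category is
$\D_0\boxtimes\A\boxtimes\E$.

The modules of $W$ can have very negative conformal weights, so we must
check that $U$ is of CFT type. If $m=0$ then $U=W$. Otherwise $U$ is the
direct sum of the modules
$$L(0,\lambda_1^*)\otimes L(\lambda_1,\lambda_2^*)\otimes\cdots\otimes
L(\lambda_{m-1},\lambda_m^*)\otimes L(\lambda_m^t,0),$$
where $\lambda_j$ runs over the dominant weights of level at most $N_j$
in the root lattice of $\lsl_k$, and $\lambda^*$ is the dual weight. If
$s\le1$ then $\lambda_m=0$ and the last factor is absent. Now add the
weights (\ref{weight}). For $1\le j<m$ we have $p_{j-1}+p_{j+1}=2p_j$, so
the terms involving $\lambda_j$ alone sum to
$C(\lambda_j)-2\bracket{\lambda_j,\rho}=|\lambda_j|^2$. By
(\ref{casimir}), the terms involving $\lambda_m$ alone sum to
\begin{multline*}
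\frac{p_m+v}{2p_m}\,C(\lambda_m)-\bracket{\lambda_m,\rho}
+\frac{v}{2p_m}\,C(\lambda_m^t)-\bracket{\lambda_m^t,\rho}\\
=\frac12|\lambda_m|^2+v\,b(\lambda_m)-\bracket{\lambda_m^t,\rho}.
\end{multline*}
The entries of $\rho$ for $\lsl_s$ have modulus at most $(s-1)/2$, so
$\bracket{\lambda_m^t,\rho}\le(s-1)b(\lambda_m)\le v\,b(\lambda_m)$. The
remaining terms are
$-\bracket{\lambda_j,\lambda_{j+1}^*}\ge-|\lambda_j||\lambda_{j+1}|$.
The lowest weight of the summand is therefore at least
$$\frac12|\lambda_1|^2+\frac12\sum_{j=1}^{m-1}
\bigl(|\lambda_j|-|\lambda_{j+1}|\bigr)^2,$$
which is positive unless every $\lambda_j$ is zero. Thus $U$ is of CFT
type.

The vectors of weight one lie in summands other than $W$. These summands
have no vectors of weight zero, so $L_1U_1=0$, and $U$ is
self-contragredient by Li's criterion \cite{Li}. It is $C_2$-cofinite
because it is a finite sum of simple $W$-modules, and it is then rational
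because its module category is semisimple.
\end{pf}

\section{Conformal Blocks over a Complete Curve}

Let $V$ be a strongly rational vertex operator algebra of central charge
$c$. Let $\VV$ be its sheaf of coinvariants on $\overline{\M}_{g,1}$, with
$V$ itself placed at the marked point, and let $\Hodge$ be the determinant
of the Hodge bundle. We need the following results.

\begin{alist}
\item The sheaf $\VV$ is a vector bundle. Its fiber at a nodal curve is
the direct sum, over the simple modules $X$, of the coinvariants of the
normalization with $X$ and its contragredient placed at the two preimages
of the node. The isomorphism inserts there the identity of the lowest
weight space of $X$ \cite{DGT2}.
\item Over $\M_{g,1}$ the bundle has a projectively flat holomorphic
connection, given by an action of $c/2$ times the Atiyah algebra of
$\Hodge$. In particular
$c_1(\VV)=\operatorname{rank}(\VV)\,\frac c2\,c_1(\Hodge)$
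\cite{DGT1,DGT3}.
\item The coinvariants make the category of $V$-modules into a modular
category $\Cat_V$, with the same fusion rules and twists as $\Rep V$. The
monodromy of $\VV$ factors through $\Mod$ and is $\Phi_{\Cat_V}$
\cite{DW}.
\end{alist}

We fix orientation conventions so that (c) holds as stated. The opposite
convention replaces each manifold by its mirror image, which for
$\PP(N,k;\zeta)$ only conjugates the invariant. The paper \cite{DW} does
not identify $\Cat_V$ with $\Rep V$ as a braided category, and we do not
need to.

\begin{lemma}\label{transfer}
The decomposition in Proposition~\ref{chain} also holds for $\Cat_U$, with
factors $\A$ and $\E$ of the same description.
\end{lemma}

\begin{pf}
The modules in the first factor of $\Rep U$ span a fusion subcategory of
$\Cat_U$ with the same fusion rules and twists. By Lemma~\ref{recognize}
it is $\PP(N,k;e^{2\pi iv/p})$, and so it is a direct factor. It has no
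nontrivial invertible objects, so the modules in $\A$ lie in its
complement. The double braiding of two invertible objects is determined by
the twists. Hence these modules still span a modular subcategory, which
splits off as well. What remains has as many simple objects as $\E$.
\end{pf}

The vacuum vector is invariant under changes of coordinate, so it defines
an algebraic section of $\VV$.

\begin{lemma}\label{vacuum}
The vacuum section does not vanish identically on $\M_{g,1}$.
\end{lemma}

\begin{pf}
Evaluate it at a rational curve with $g$ nodes, using (a). Its component
in the summand with $X=V$ at every node is the class of a tensor product
of vacuum vectors on the sphere. This class is nonzero, since the
correlation function of $V$ takes the value $1$ on it. As $\VV$ is locally
free and $\overline{\M}_{g,1}$ is irreducible, the section is nonzero on a
dense open set.
\end{pf}

From now on fix any countable set $\mathcal V$ of strongly rational vertex
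operator algebras which contains all the $U(N,v,k)$.

\begin{lemma}\label{curve}
There is a smooth projective curve $B$ with a map to $\M_{g,1}$ such that
$\pi_1(B)\to\Mod$ is onto, and such that no $V\in\mathcal V$ has its
vacuum section vanishing identically on $B$.
\end{lemma}

\begin{pf}
By Lemma~\ref{vacuum} the vacuum sections vanish on countably many proper
closed subsets of $\M_{g,1}$. For each of them, the points of $\M_g$ whose
entire fiber lies in the subset form a proper closed set.

Since $g\ge4$, both the boundary and the locus of curves with
automorphisms have codimension at least two in the Satake compactification
of $\M_g$. A very general curve $B_0$ cut out by hyperplanes therefore
misses them, and lies in none of the closed sets just described. By the
Lefschetz theorem for smooth quasi-projective varieties \cite{GM},
$\pi_1(B_0)$ maps onto the fundamental group of the locus without
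automorphisms, which is $\Mod$. The universal curve over $B_0$ is a smooth
projective surface, and its fundamental group maps onto $\pi_1(B_0)$. Take
for $B$ a very general hyperplane section of this surface, and apply the
Lefschetz theorem again.
\end{pf}

The curve $B$ has genus at least two. Write $B=\HH/\Gamma$, where $\HH$ is
the hyperbolic plane of curvature $-1$, with Laplacian $\Delta$. We obtain
a holomorphic map $F\colon\HH\to\T$, equivariant for a surjection
$F_*\colon\Gamma\to\Mod$. Put
$$\delta=\frac{\deg(\Hodge|_B)}{|\chi(B)|}.$$
This is positive, because $\Hodge$ is ample on the Satake
compactification.

\begin{proposition}\label{subharmonic}
For each $V\in\mathcal V$ there is an upper semicontinuous, locally
integrable function $u\colon\HH\to[-\infty,\infty)$, the sum of a
subharmonic function and a smooth one, such that
$$\Delta u\ge-\frac{c\,\delta}2,\qquad
u(\gamma z)\le u(z)+\log\|\Phi_{\Cat_V}(F_*\gamma)\|\quad(\gamma\in\Gamma).$$
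\end{proposition}

\begin{pf}
Let $d$ be the rank of $\VV$. A trivialization of $\Hodge$ over $\HH$
turns the projective connection into a flat one, and we trivialize $\VV$
over $\HH$ by a flat frame. In this frame $\gamma$ acts by
$j_\gamma(z)\,\Phi_{\Cat_V}(F_*\gamma)$, for a nowhere vanishing
holomorphic function $j_\gamma$. The vacuum becomes a holomorphic map
$f\colon\HH\to\CC^d$, not identically zero, with
$$f(\gamma z)=j_\gamma(z)\,\Phi_{\Cat_V}(F_*\gamma)f(z).$$
Our matrices have determinant one, so $j_\gamma^d$ is a factor of
automorphy for $\det\VV|_B$. Give this line bundle a Hermitian metric of
constant curvature, and write it as $e^{-dh}|\cdot|$. Then
$h(\gamma z)=h(z)+\log|j_\gamma(z)|$, and
$$d\,\Delta h=\frac{2\pi\deg(\VV|_B)}{\operatorname{Area}(B)}
=\frac{d\,c\,\delta}{2}$$
by (b). Since $\log\|f\|$ is subharmonic, $u=\log\|f\|-h$ has the required
properties.
\end{pf}

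\section{A Random Walk on the Mapping Class Group}

Choose a compact fundamental polygon $\Omega$ for $\Gamma$. For almost
every $z\in\HH$ there is a unique $[z]\in\Gamma$ with $z\in[z]\Omega$. Let
$S$ be a finite symmetric generating set of $\Gamma$ containing the
identity. Choose $R$ so large that the ball of radius $R$ about any point
of $\Omega$ contains $S\Omega$ in its interior, and let $\eta\in(0,1)$ be
the fraction of the ball which $S\Omega$ occupies.

Define a Markov chain as follows. The point $z_0$ is uniformly distributed
in $\Omega$. Given $z_i$, toss a coin which shows heads with probability
$\eta$. On heads, choose $z_{i+1}$ uniformly in $[z_i]S\Omega$. On tails,
choose it uniformly in the rest of the ball of radius $R$ about $z_i$. If
the coin is ignored, $z_{i+1}$ is simply uniform in that ball. Let
$\tau_n$ be the number of tosses up to the $n$th head, and put
$$\gamma_n=[z_{\tau_n}],\qquad \phi_n=F_*\gamma_n.$$

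\begin{lemma}\label{walk}
The sequence $\phi_n$ is a random walk on $\Mod$ with independent,
identically distributed increments. Their law has an exponential moment,
and its support contains the identity and a symmetric generating set.
\end{lemma}

\begin{pf}
The point $\gamma_n^{-1}z_{\tau_n}$ is uniform in $\Omega$, and is
independent of $\gamma_n$ and of everything earlier. The transition rule
commutes with $\Gamma$. Hence the pairs
$(\gamma_n^{-1}\gamma_{n+1},\,\tau_{n+1}-\tau_n)$ are independent and
identically distributed. The word length of $\gamma_1$ is at most a
constant times $\tau_1$, which is geometrically distributed with mean
$1/\eta$. If the first toss is a head then $\gamma_1$ is uniform in $S$.
\end{pf}

For a modular category $\Cat$, the theorem of Furstenberg and Kesten gives
a Lyapunov exponent
\begin{equation}\label{lyap}
\Lyap(\Cat)=\lim_{n\to\infty}\frac1n\log\|\Phi_\Cat(\phi_n)\|
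=\inf_n\frac1n\,\EE\log\|\Phi_\Cat(\phi_n)\|.
\end{equation}
The limit exists almost surely, and both formulas hold for any operator
norm. The exponent is additive under $\boxtimes$ and vanishes on pointed
categories.

The function $w\mapsto2\log\cosh(\operatorname{dist}(z,w)/2)$ has
Laplacian $1$. Let $\beta>0$ be its mean over the ball of radius $R$ about
$z$. Subtracting a multiple of this function and using the mean value
inequality, we find that for a constant $a$,
\begin{equation}\label{mean}
\Delta u\ge a\quad\text{implies}\quad
\EE\bigl(u(z_{i+1})\mid z_i\bigr)\ge u(z_i)+a\beta,
\end{equation}
with equality if $\Delta u=a$. Put
$$D=6\pi\delta\beta/\eta.$$

\begin{proposition}\label{lower}
If $V\in\mathcal V$ has central charge $c$, then
$$\Lyap(\Cat_V)\ge-\frac{c}{12\pi}\,D.$$
\end{proposition}

\begin{pf}
Take $u$ from Proposition~\ref{subharmonic}, and write
$x_i=\log\|\Phi_{\Cat_V}(F_*[z_i])\|$. Then
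$u(z_i)\le x_i+\sup_\Omega u$, and $\EE u(z_0)$ is finite. So
(\ref{mean}) gives
$$\EE x_i\ge-\frac{c\,\delta\beta}{2}\,i-O(1).$$
Almost surely $\tau_n/n\to1/\eta$. For $\tau_n\le i<\tau_{n+1}$, the
difference $|x_i-x_{\tau_n}|$ is at most a constant times
$\tau_{n+1}-\tau_n$, which is $o(n)$. Hence
$x_i/i\to\eta\Lyap(\Cat_V)$ almost surely. The steps of the chain are
bounded, so $x_i/i$ is bounded and its expectation has the same limit.
Thus $\eta\Lyap(\Cat_V)\ge-c\,\delta\beta/2$.
\end{pf}

\section{Volumes of Mapping Tori}

We now show that the same constant $D$ bounds the growth of volume. If $M$
is not hyperbolic, $\Vol(M)$ will mean its simplicial volume, scaled to
agree with the volume on hyperbolic manifolds.

For $X,Y\in\T$, consider the quasi-Fuchsian manifold with these conformal
structures at its two ends. Let $V_C(X,Y)$ be the volume of its convex
core and $V_R(X,Y)$ its renormalized volume. We use the following facts.

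\begin{alist}
\item The difference $V_C-V_R$ is bounded, and $V_R$ is Lipschitz in each
variable for the Weil--Petersson metric, with constants depending only on
$g$ \cite{Schlenker}.
\item Let $Y_t$ be a holomorphic family with parameter $t=x+iy$. Let $\xi$
be the harmonic Beltrami differential representing $\partial/\partial t$,
and let $\|\xi\|^2$ be the integral of $|\xi|^2$ against hyperbolic area.
Then for every $X$,
$$(\partial_x^2+\partial_y^2)\,V_R(X,Y_t)=\|\xi\|^2$$
\cite{McMullen,TT,KS}.
\item The form $\pi^{-2}\|\xi\|^2\,dx\wedge dy$ represents the first
Mumford class, which on $\M_g$ equals $12\,c_1(\Hodge)$ \cite{Wolpert1}.
\end{alist}

\begin{remark}
The constant in (b) matters, and normalizations vary, so we indicate how
to check it. For the renormalized volume of (a), the first variation is
$\operatorname{Re}\int\varphi\,\xi$, where $\varphi$ is the Schwarzian
derivative at infinity \cite{BBB}. The left side of (b) does not depend on
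$X$, so take $X=Y_0$. By the Ahlfors--Weill formula, $\varphi$ has
pointwise hyperbolic norm $|t\xi|/2$ to first order. Hence
$V_R(Y_0,Y_t)=|t|^2\|\xi\|^2/4+o(|t|^2)$.
\end{remark}

Fix $o\in\Omega$ and let $X=F(o)$.

\begin{lemma}\label{drift}
Almost surely $V_R(X,\phi_nX)/n\to D$. Moreover
$\EE V_R(X,\phi_nX)=nD+O(1)$.
\end{lemma}

\begin{pf}
Let $w(z)=V_R(X,F(z))$. By (a) and the compactness of $B$, the function
$w$ is Lipschitz. By (b), $\Delta w$ is $\Gamma$-invariant, and by (c) its
mean over $B$ is
$$\frac{12\pi^2\deg(\Hodge|_B)}{2\pi|\chi(B)|}=6\pi\delta.$$
We can therefore add a smooth function on $B$ to $w$, and obtain a
Lipschitz function $w'$ with $\Delta w'=6\pi\delta$. By (\ref{mean}),
$w'(z_i)-6\pi\delta\beta\,i$ is a martingale with bounded increments. It
is thus $o(i)$ almost surely. By optional stopping, its expectation at
time $\tau_n$ is $\EE w'(z_0)$. Finally
$w'(z_{\tau_n})-V_R(X,\phi_nX)$ is bounded, $\tau_n/n\to1/\eta$, and
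$\EE\tau_n=n/\eta$.
\end{pf}

To pass to mapping tori we need an error term which is uniform in the
mapping class. Let $P$ and $P'$ be pants decompositions of $\Sigma$ with no
curve in common. By Thurston's hyperbolization theorem,
$$Q(P,P')=\bigl(\Sigma\times[0,1]\bigr)\setminus
\bigl(P\times\{0\}\cup P'\times\{1\}\bigr)$$
has a complete hyperbolic metric of finite volume, whose boundary consists
of totally geodesic thrice-punctured spheres.

\begin{lemma}\label{cusp}
If $P$ has length at most $\ell$ on $Y$ and $P'$ has length at most $\ell$
on $Y'$, then $\Vol Q(P,P')\le V_R(Y,Y')+C(g,\ell)$.
\end{lemma}

\begin{pf}
The double of $Q(P,P')$ is a cusped hyperbolic link complement in
$\Sigma\times S^1$. By the hyperbolic Dehn surgery theorem
\cite{Thurston}, for large $n$ there is a hyperbolic orbifold structure on
$\Sigma\times S^1$ with cone angle $2\pi/n$ along the link. As
$n\to\infty$ its volume tends to $2\Vol Q(P,P')$, and the length of the
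link tends to zero. By Mostow rigidity the reflection of the double is
realized by an isometry. Half of the orbifold is thus a hyperbolic
structure on $\Sigma\times[0,1]$ with convex boundary, bent along $P$ and
$P'$ and totally geodesic elsewhere. This is the convex core of a
quasi-Fuchsian manifold (compare \cite{BO}), say with conformal boundary
$(Y_1,Y_1')$.

Choose $n$ so large that $V_C(Y_1,Y_1')\ge\Vol Q(P,P')-1$, and that $P$
and $P'$ have length at most $1$ on the boundary of the core. By the
theorem of Sullivan, Epstein and Marden \cite{EM}, their lengths on $Y_1$
and $Y_1'$ are then bounded by a universal constant. A surface on which
$P$ has length $\ell$ lies within Weil--Petersson distance
$\sqrt{2\pi\ell}$ of the single point of the completion at which $P$ is
pinched \cite{Wolpert2}. So the distances from $Y$ to $Y_1$ and from $Y'$
to $Y_1'$ are bounded in terms of $\ell$, and (a) completes the proof.
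\end{pf}

\begin{proposition}\label{upper}
There is a constant $C$ such that
$\Vol(M_\phi)\le V_R(X,\phi X)+C$ for all $\phi\in\Mod$. Consequently
$$\limsup_{n\to\infty}\frac{\Vol(M_{\phi_n})}{n}\le D
\quad\text{almost surely},$$
and $\EE\Vol(M_{\phi_n})\le nD+O(1)$.
\end{proposition}

\begin{pf}
Fix pants decompositions $P_0,\ldots,P_{3g-2}$, no two of which share a
curve. Since $P_0$ has only $3g-3$ curves, there is a $j\ge1$ for which
$\phi P_j$ shares no curve with $P_0$. Stack $Q(P_0,\phi P_j)$ and
$Q(\phi P_j,\phi P_0)$, and identify the two ends by $\phi$. All
thrice-punctured spheres are isometric, so the result is a complete
hyperbolic manifold, and it is a link complement in $M_\phi$. Dehn filling
does not increase simplicial volume \cite{Thurston}, so
$$\Vol(M_\phi)\le\Vol Q(P_0,\phi P_j)+\Vol Q(P_j,P_0).$$
The last term takes finitely many values. The length of $\phi P_j$ on
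$\phi X$ is that of $P_j$ on $X$, so Lemma~\ref{cusp} bounds the other
term. The consequences follow from Lemma~\ref{drift}.
\end{pf}

\section{Growth of the Invariants}

\begin{definition}\label{rate}
A modular category $\Cat$ \emph{grows at rate at least $r$} if both of the
following hold as $n\to\infty$, where $\phi=\phi_n$.
\begin{alist}
\item With probability tending to one, $M_\phi$ is hyperbolic and
$$\limsup_{j\to\infty}
\frac{\log|Z_\Cat(M_{\phi^j})|}{\Vol(M_{\phi^j})}\ge r.$$
\item With probability bounded away from zero, $M_\phi$ is hyperbolic and
$$\log|Z_\Cat(M_\phi)|\ge r\Vol(M_\phi).$$
\end{alist}
\end{definition}

\begin{lemma}\label{compare}
If $0<r<\Lyap(\Cat)/D$, then $\Cat$ grows at rate at least $r$.
\end{lemma}

\begin{pf}
Write $\Phi=\Phi_\Cat$. By Lemma~\ref{walk} and Maher's theorem
\cite{Maher}, $\phi_n$ is pseudo-Anosov with probability tending to one,
and then $M_{\phi_n}$ is hyperbolic. Aoun and Sert \cite{AS} prove that
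for a product of independent, identically distributed invertible matrices
with finite first moment, $\frac1n\log\spr$ converges in probability to
the Lyapunov exponent. They assume no irreducibility. Applying this to
determinant one lifts of the increments, we get
$\frac1n\log\spr\Phi(\phi_n)\to\Lyap(\Cat)$ in probability. Part (a)
follows from (\ref{covers}) and Proposition~\ref{upper}.

For (b), choose $\psi_1,\ldots,\psi_t\in\Mod$ such that the $\Phi(\psi_i)$
span the algebra generated by $\Phi(\Mod)$. On this algebra the seminorm
$\max_i|\tr(A\,\Phi(\psi_i))|$ vanishes exactly on the radical. The
spectral radius of $A$ depends only on its class modulo the radical.
Hence there is an $\epsilon>0$ such that
$$\max_i|\tr\Phi(\phi\psi_i)|\ge\epsilon\,\spr\Phi(\phi)
\qquad\text{for all }\phi\in\Mod.$$
By Lemma~\ref{walk} there is an $n_0$ such that $\phi_{n_0}$ takes each
value $\psi_i$ with positive probability. So, conditionally on $\phi_n$,
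the inequality
$|Z_\Cat(M_{\phi_{n+n_0}})|\ge\epsilon\,\spr\Phi(\phi_n)$ holds with
probability bounded below. We conclude as in (a).
\end{pf}

\begin{theorem}\label{general}
Let $V\in\mathcal V$ be a strongly rational vertex operator algebra of
central charge $c<0$. Then $\Cat_V$ grows at rate at least $r$ whenever
$0<r<-c/12\pi$.
\end{theorem}

\begin{pf}
Combine Proposition~\ref{lower} and Lemma~\ref{compare}.
\end{pf}

Any given $V$ can be included in $\mathcal V$, so the theorem applies to
every strongly rational vertex operator algebra of negative central
charge.

\begin{theorem}\label{main}
Let $N,v\ge2$. There is a constant $C$, depending only on $N$, $v$ and the
random walk, with the following property. For every allowed $k$, put
$\kappa=(N+k)/v$, and let $\PP=\PP(N,k;e^{2\pi i/\kappa})$ be the
$\mathrm{PSU}(N)$ category at shifted level $\kappa$. Then
\begin{equation}\label{final}
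\frac{\Lyap(\PP)}{D}>\frac{\kappa}{2\pi}\,I(N,v)-C.
\end{equation}
The right side is positive for all large $k$, and whenever it is positive
$\PP$ grows at least at that rate.
\end{theorem}

\begin{pf}
Let $U=U(N,v,k)$. By Lemma~\ref{transfer},
$$\Lyap(\Cat_U)=\Lyap(\PP)+\Lyap(\A)+\Lyap(\E),$$
and $\Lyap(\A)=0$. The category $\E$ has at most $2^v$ simple objects.
There are only finitely many such modular categories \cite{BNRW}, so
$\Lyap(\E)$ is bounded independently of $k$. By Propositions~\ref{lower}
and~\ref{chain},
$$\frac{\Lyap(\Cat_U)}{D}\ge-\frac{c}{12\pi}
=\frac{\kappa}{2\pi}\,I(N,v)+O(1).$$
This proves (\ref{final}). Since $I(N,v)\ge1$, the last sentence follows
from Lemma~\ref{compare}.
\end{pf}

The walk does not depend on the level, so we may also fix its length and
let the level grow.

\begin{corollary}\label{norms}
There is a constant $C_0$, depending only on the walk, such that for all
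$N,v\ge2$ and all $n$,
$$\liminf_{k\to\infty}\ \frac{2\pi}{\kappa}\,\EE\log\|\Phi_\PP(\phi_n)\|
\ \ge\ I(N,v)\bigl(\EE\Vol(M_{\phi_n})-C_0\bigr).$$
Here $k$ runs through the allowed values, and the state spaces may be
given arbitrary norms.
\end{corollary}

\begin{pf}
By (\ref{lyap}) and (\ref{final}) the left side is at least $I(N,v)\,nD$.
Now apply Proposition~\ref{upper}.
\end{pf}

\begin{remark}
If $N\equiv0$ or $1\bmod v$, the factor $\E$ is trivial and no unknown
constant appears. Every positive rate below $-c/12\pi$ is then attained,
with $c$ computed exactly from (\ref{charge}). For $v=N$ this bound is
$$\frac{(N-1)(k-1)(Nk+N+k)}{12\pi(N+k)},$$
for every $k\ge2$ prime to $N$. For $N=v=2$ it becomes
$(p-3)(3p-4)/12\pi p$, for every odd $p\ge5$. This is asymptotic to the
rate $p/4\pi$ of Chen and Yang.
\end{remark}

\begin{remark}
Let $\mathfrak g$ be any simple Lie algebra, and fix a denominator $v$
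which is prime to the lacing number and at least the Coxeter number. The
rational principal W-algebra at shifted level $\kappa=p/v$ has central
charge $-6\kappa I+O(1)$, where $I$ is the Dynkin index of the principal
$\lsl_2$. So Theorem~\ref{general} gives the analogue of (\ref{headline})
for the TQFT of that algebra. To transfer the bound to the quantum group
one needs a substitute for Lemma~\ref{recognize}. The closely related
Kazhdan--Lusztig correspondence at admissible level is proven for type $A$
in \cite{LW}. We have not carried out the transfer in other types, and in
particular not for the theories on the dual alcove studied in
\cite{Sawin}.
\end{remark}

\begin{remark}
Theorem~\ref{main} suggests a volume conjecture for $\mathrm{PSU}(N)$. For
a closed hyperbolic $M$ and a fixed denominator $v$, the quantity
$(2\pi/\kappa)\log|Z_\kappa(M)|$ should in general tend to
$I(N,v)\Vol(M)$. We have proven no upper bound. One would show that a
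level of small denominator cannot see the larger volume of the principal
connection, and would complete the Chern--Simons interpretation of the
denominator.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AS} R. Aoun and C. Sert, \emph{Law of large numbers for the
spectral radius of random matrix products}, Amer. J. Math. 143 (2021);
arXiv:1908.07469.

\bibitem{Ar1} T. Arakawa, \emph{Associated varieties of modules over
Kac--Moody algebras and $C_2$-cofiniteness of W-algebras}, Int. Math. Res.
Not. (2015).

\bibitem{Ar2} T. Arakawa, \emph{Rationality of W-algebras: principal
nilpotent cases}, Ann. of Math. 182 (2015).

\bibitem{AvE} T. Arakawa and J. van Ekeren, \emph{Modularity of relatively
rational vertex algebras and fusion rules of principal affine W-algebras},
Comm. Math. Phys. 370 (2019); arXiv:1612.09100.

\bibitem{BDKY} G. Belletti, R. Detcherry, E. Kalfagianni and T. Yang,
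\emph{Growth of quantum $6j$-symbols and applications to the volume
conjecture}, J. Differential Geom. 120 (2022).

\bibitem{BO} F. Bonahon and J.-P. Otal, \emph{Laminations mesur\'ees de
plissage des vari\'et\'es hyperboliques de dimension 3}, Ann. of Math. 160
(2004).

\bibitem{BBB} M. Bridgeman, J. Brock and K. Bromberg, \emph{Schwarzian
derivatives, projective structures, and the Weil--Petersson gradient flow
for renormalized volume}, Duke Math. J. 168 (2019).

\bibitem{BB} J. Brock and K. Bromberg, \emph{Inflexibility,
Weil--Petersson distance, and volumes of fibered 3-manifolds}, Math. Res.
Lett. 23 (2016).

\bibitem{BNRW} P. Bruillard, S.-H. Ng, E. Rowell and Z. Wang,
\emph{Rank-finiteness for modular categories}, J. Amer. Math. Soc. 29
(2016).

\bibitem{CY} Q. Chen and T. Yang, \emph{Volume conjectures for the
Reshetikhin--Turaev and the Turaev--Viro invariants}, Quantum Topol. 9
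(2018); arXiv:1503.02547.

\bibitem{Creutzig} T. Creutzig, \emph{Fusion categories for affine vertex
algebras at admissible levels}, Selecta Math. 25 (2019); arXiv:1807.00415.

\bibitem{CGY} T. Creutzig, T. Gannon and J. Yang, \emph{Classification and
VOA reconstruction of braided fusion categories of type $\lsl_N$},
arXiv:2611.41450.

\bibitem{CKM1} T. Creutzig, S. Kanade and R. McRae, \emph{Tensor
categories for vertex operator superalgebra extensions}, Mem. Amer. Math.
Soc. 295 (2024).

\bibitem{CKM2} T. Creutzig, S. Kanade and R. McRae, \emph{Gluing vertex
algebras}, Adv. Math. 396 (2022); arXiv:1906.00119.

\bibitem{DGT1} C. Damiolini, A. Gibney and N. Tarasca, \emph{Conformal
blocks from vertex algebras and their connections on
$\overline{\M}_{g,n}$}, Geom. Topol. 25 (2021).

\bibitem{DGT2} C. Damiolini, A. Gibney and N. Tarasca, \emph{On
factorization and vector bundles of conformal blocks from vertex algebras},
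Ann. Sci. \'Ec. Norm. Sup\'er. 57 (2024).

\bibitem{DGT3} C. Damiolini, A. Gibney and N. Tarasca, \emph{Vertex
algebras of CohFT-type}, in Facets of Algebraic Geometry I, Cambridge Univ.
Press, 2022.

\bibitem{DW} C. Damiolini and L. Woike, \emph{Modular functors from
conformal blocks of rational vertex operator algebras}, arXiv:2507.05845.

\bibitem{DE} B. Deroin and J. March\'e, \emph{Toledo invariants of
topological quantum field theories}, preprint, 2022.

\bibitem{DK} R. Detcherry and E. Kalfagianni, \emph{Gromov norm and
Turaev--Viro invariants of 3-manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. 53
(2020).

\bibitem{EM} D. B. A. Epstein and A. Marden, \emph{Convex hulls in
hyperbolic space, a theorem of Sullivan, and measured pleated surfaces},
London Math. Soc. Lecture Note Ser. 111, 1987.

\bibitem{EKMZ} A. Eskin, M. Kontsevich, M. M\"oller and A. Zorich,
\emph{Lower bounds for Lyapunov exponents of flat bundles on curves}, Geom.
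Topol. 22 (2018).

\bibitem{FG} B. Feigin and S. Gukov, \emph{VOA$[M_4]$}, J. Math. Phys. 61
(2020).

\bibitem{FKW} E. Frenkel, V. Kac and M. Wakimoto, \emph{Characters and
fusion rules for W-algebras via quantized Drinfeld--Sokolov reduction},
Comm. Math. Phys. 147 (1992).

\bibitem{Godfard} P. Godfard, \emph{Hodge structures on conformal blocks},
preprint, 2024.

\bibitem{GM} M. Goresky and R. MacPherson, \emph{Stratified Morse Theory},
Springer, 1988.

\bibitem{Huang} Y.-Z. Huang, \emph{Rigidity and modularity of vertex tensor
categories}, Commun. Contemp. Math. 10 (2008).

\bibitem{HKL} Y.-Z. Huang, A. Kirillov, Jr. and J. Lepowsky, \emph{Braided
tensor categories and extensions of vertex operator algebras}, Comm. Math.
Phys. 337 (2015); arXiv:1406.3420.

\bibitem{KW} D. Kazhdan and H. Wenzl, \emph{Reconstructing monoidal
categories}, Adv. Soviet Math. 16, Part 2 (1993).

\bibitem{KM} S. Kojima and G. McShane, \emph{Normalized entropy versus
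volume for pseudo-Anosovs}, Geom. Topol. 22 (2018).

\bibitem{KS} K. Krasnov and J.-M. Schlenker, \emph{On the renormalized
volume of hyperbolic 3-manifolds}, Comm. Math. Phys. 279 (2008).

\bibitem{Li} H. Li, \emph{Symmetric invariant bilinear forms on vertex
operator algebras}, J. Pure Appl. Algebra 96 (1994).

\bibitem{LW} J. Liu and X. Wang, \emph{A Kazhdan--Lusztig correspondence at
admissible levels in type $A$}, arXiv:2611.39815.

\bibitem{LS} T. Lyons and D. Sullivan, \emph{Function theory, random paths
and covering spaces}, J. Differential Geom. 19 (1984).

\bibitem{Maher} J. Maher, \emph{Random walks on the mapping class group},
Duke Math. J. 156 (2011).

\bibitem{MW} G. Masbaum and H. Wenzl, \emph{Integral modular categories and
integrality of quantum invariants at roots of unity of prime order}, J.
Reine Angew. Math. 505 (1998).

\bibitem{McMullen} C. McMullen, \emph{The moduli space of Riemann surfaces
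is K\"ahler hyperbolic}, Ann. of Math. 151 (2000).

\bibitem{MWYY} Y. Meng, B. Wu, T. Yang and Y. Yang, \emph{On the volume
conjectures for Dehn-filled 3-manifolds along fundamental shadow link
complements with big volume}, arXiv:2611.08517.

\bibitem{Mueger} M. M\"uger, \emph{On the structure of modular categories},
Proc. London Math. Soc. 87 (2003).

\bibitem{Ohtsuki} T. Ohtsuki, \emph{On the asymptotic expansion of the
quantum $\mathrm{SU}(2)$ invariant at $q=\exp(4\pi\sqrt{-1}/N)$ for closed
hyperbolic 3-manifolds obtained by integral surgery along the figure-eight
knot}, Algebr. Geom. Topol. 18 (2018).

\bibitem{OS} V. Ostrik and M. Sun, \emph{Level-rank duality via tensor
categories}, Comm. Math. Phys. 326 (2014).

\bibitem{RT} N. Reshetikhin and V. Turaev, \emph{Invariants of 3-manifolds
via link polynomials and quantum groups}, Invent. Math. 103 (1991).

\bibitem{Sawin} S. F. Sawin, \emph{Quantum groups at roots of unity and
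modularity}, J. Knot Theory Ramifications 15 (2006).

\bibitem{Sawin2} S. F. Sawin, \emph{Closed subsets of the Weyl alcove and
TQFTs}, Pacific J. Math. 228 (2006).

\bibitem{Schlenker} J.-M. Schlenker, \emph{The renormalized volume and the
volume of the convex core of quasifuchsian manifolds}, Math. Res. Lett. 20
(2013).

\bibitem{Shen} C. Shen, \emph{The Chen--Yang volume conjecture for long
integral fillings of fundamental shadow links}, arXiv:2609.11839.

\bibitem{TT} L. Takhtajan and L.-P. Teo, \emph{Liouville action and
Weil--Petersson metric on deformation spaces, global Kleinian reciprocity
and holography}, Comm. Math. Phys. 239 (2003).

\bibitem{Thurston} W. Thurston, \emph{The Geometry and Topology of
Three-Manifolds}, Princeton lecture notes, 1979.

\bibitem{Turaev} V. Turaev, \emph{Quantum Invariants of Knots and
3-Manifolds}, de Gruyter, 1994.

\bibitem{Viaggi} G. Viaggi, \emph{Volumes of random 3-manifolds}, J. Topol.
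14 (2021).

\bibitem{Witten} E. Witten, \emph{Quantum field theory and the Jones
polynomial}, Comm. Math. Phys. 121 (1989).

\bibitem{Wolpert1} S. Wolpert, \emph{Chern forms and the Riemann tensor for
the moduli space of curves}, Invent. Math. 85 (1986).

\bibitem{Wolpert2} S. Wolpert, \emph{Behavior of geodesic-length functions
on Teichm\"uller space}, J. Differential Geom. 79 (2008).

\bibitem{WY} K. H. Wong and T. Yang, \emph{On the volume conjecture for
hyperbolic Dehn-filled 3-manifolds along the figure-eight knot},
arXiv:2003.10053.

\end{thebibliography}

\end{document}
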